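\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ku}{\kappa_{\mathrm u}}
\newcommand{\tu}{\tau_{\mathrm u}}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\sF}{\mathsf F}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
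\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gap}{gap}

\title{A Residually Finite Group with Uniform Property $(\tau)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finitely generated group is uniformly $(\tau)$ if its finite quotients are
expanders with respect to all their generating sets, with one constant.
Lubotzky and Yao proved that no infinite linear group has this property, and
asked whether a residually finite group can have it without being uniformly
$(T)$.

We construct, for every prime $p\geq7$, an infinite finitely generated
residually-$p$ group which is uniformly $(\tau)$ and does not have
Property~$(T)$. In particular, there is an infinite tower of finite $p$-groups
which are expanders with respect to every choice of generators.
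\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a finite generating set of a group $\Gamma$. The Kazhdan constant
$\kappa(\Gamma,S)$ is the infimum of
\[
\max_{s\in S}\|\pi(s)v-v\|
\]
over all unit vectors $v$ in unitary representations $\pi$ without nonzero
invariant vectors. Allowing only representations with finite image gives the
constant $\tau(\Gamma,S)$. Following \cite{LY}, put
\[
\ku(\Gamma)=\inf_S\kappa(\Gamma,S),
\qquad
\tu(\Gamma)=\inf_S\tau(\Gamma,S),
\]
where $S$ runs through the finite generating sets of all sizes. The group is
\emph{uniformly $(T)$} if $\ku(\Gamma)>0$, and \emph{uniformly $(\tau)$} if
$\tu(\Gamma)>0$.

The study of how expansion depends on generators goes back to Lubotzky and
Weiss \cite{LW}. Gelander and \.Zuk \cite{GZ} found the first Kazhdan groups with
$\ku=0$, and Osin \cite{Osin} showed that $\ku$ vanishes for infinite
hyperbolic groups. Recently Lubotzky and Yao \cite{LY} proved that
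$\tu(\Gamma)=\ku(\Gamma)=0$ whenever $\Gamma$ has an infinite linear quotient;
see \cite{Yao,GLY} for $\kappa$ on generating sets of bounded size. Infinite
uniformly $(T)$ groups do exist, by Osin and Sonkin \cite{OS}, but their examples
have bounded exponent and so have only finitely many finite quotients.

For finite groups, Breuillard and Gamburd \cite{BG} showed that the groups
$\operatorname{SL}_2(\Fp)$ are expanders with respect to all generators when $p$
ranges over a suitable set of density one. Becker and Breuillard \cite{BB}
extended this to simple groups of bounded rank. These families do not give a
uniformly $(\tau)$ group. Indeed, a group with infinitely many different
finite simple quotients maps onto long direct products, and this forces $\tu=0$
\cite{LY}. For solvable groups and towers of $p$-groups, the uniform results
known to us concern the diameter \cite{AB,Bradford} and fall short of
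expansion.

This leaves a basic question: can an infinite residually finite group be
uniformly $(\tau)$ at all? Lubotzky and Yao \cite[Section~1]{LY} ask, more
precisely, whether there is a finitely generated residually finite group with
$\tu>0$ and $\ku=0$. We answer both questions.

\begin{theorem}\label{thm:main}
For every prime $p\geq7$ there is an infinite finitely generated
residually-$p$ group $\Gamma$ such that
\[
\tu(\Gamma)>0.
\]
Moreover, every proper quotient of $\Gamma$ is a finite $p$-group, and $\Gamma$
does not have Property~$(T)$. In particular $\ku(\Gamma)=0$.
\end{theorem}

Thus linearity cannot be replaced by residual finiteness in the $(\tau)$ version
of the theorem of \cite{LY}. Passing to finite quotients gives the following.

\begin{corollary}\label{cor:tower}
For every prime $p\geq7$ there are $\epsilon>0$ and an infinite finitely generated
pro-$p$ group such that $\kappa(E,S)\geq\epsilon$ for every nontrivial
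finite quotient $E$ of it and every generating set $S$ of $E$. In particular
there are such groups $E$ of every order $p^n$.
\end{corollary}

To our knowledge this is the first infinite tower of finite groups, and the
first infinite family of solvable groups, that expands with respect to all
generators. Every dense subgroup of the pro-$p$ group acts on it with a spectral
gap.

The group $\Gamma$ acts on a rooted tree of rapidly growing valency. The action
of an element below the children of a vertex is constrained by a polynomial
code, which lets us use the Weil bound. Given any generating set, we choose a
subgroup $H$ generated by $100$ words of bounded length. On most orbits, $H$ acts
through the iterated homology covers of a bouquet, and these orbits are tiny
compared with the levels of the tree. For a class of monomial representations,
which we call deep, the restriction to a typical $H$-orbit carries a random
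magnetic flux. This gives a spectral gap that does not depend on the level. The
exceptional orbits form a sparse set. We treat it using the gap at the preceding
levels, with a summable loss. All other representations are reached from deep
ones in a bounded number of commutator steps.

Osin and Sonkin \cite[Question~1.3]{OS} ask whether an infinite residually
finite group can be uniformly $(T)$. We do not settle this, but
Theorem~\ref{thm:main} shows that a negative answer cannot come from finite
quotients alone.

Section~2 contains two estimates for almost invariant vectors, and Section~3
sets up the polynomial codes. In Section~4 we define a pro-$p$ group. Its
uniform gap is proved in Sections~5 and~6. Section~7 constructs $\Gamma$, and
Section~8 completes the proof.

\section{Almost invariant vectors}

Fix a prime $p\geq7$ and put $\ee(a)=e^{2\pi ia/p}$. Vector spaces, duals and tensor
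products of finite modules are over $\Fp$ unless stated otherwise. We write
$\gamma_cE$ for the lower central series of a group $E$, and $[J,{}_mE]$ for
$[J,E,\ldots,E]$ with $m$ copies of $E$. Spaces of functions carry the
$L^2$-norm of the invariant probability measure. The representation
$\Ind_U^E\sigma$ consists of the functions with $f(gu)=\sigma(u)^{-1}f(g)$.

If a finite set $S$ of generators acts unitarily, the \emph{energy} of a vector
is
\[
\cE(f)=\sum_{s\in S}\|sf-f\|^2,
\]
and the \emph{gap} of the representation is $\inf_{f\neq0}\cE(f)/\|f\|^2$.

For a vector $u$ in a Hilbert space let $u^\sharp=uu^*/\|u\|$, with
$0^\sharp=0$. In the Hilbert--Schmidt and trace norms,
\begin{equation}\label{eq:sharp}
\|u^\sharp\|_2=\|u\|,
\qquad
\|u^\sharp-v^\sharp\|_2\leq\|u^\sharp-v^\sharp\|_1\leq3\|u-v\|.
\end{equation}
To see this, write $u^\sharp-v^\sharp=(u-v)\hat u^*+v(\hat u-\hat v)^*$, where
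$\hat u,\hat v$ are the corresponding unit vectors.

The first lemma is a form of the tensor square argument used for central
extensions and nilpotent normal subgroups; compare
\cite[Section~1.7]{BHV} and \cite{CMS}.

\begin{lemma}[Commutator step]\label{lem:step}
Let $U\leq E=\langle S\rangle$ be finite groups. For a representation $\sigma$ of
$U$, let $\gap(\sigma)$ be the gap of $\Ind_U^E\sigma$. Suppose that $v\in U$ and a
linear character $\psi$ of $U$ satisfy $\sigma(uvu^{-1})=\psi(u)\sigma(v)$ for all
$u\in U$. Then
\[
36\gap(\sigma)\geq\min\bigl\{\gap(\psi),\ \min_{\sigma'}\gap(\sigma')\bigr\},
\]
where $\sigma'$ runs through the irreducible constituents of
$\sigma\otimes\bar\sigma$ with $\sigma'(v)\neq1$.
\end{lemma}

\begin{proof}
Let $f\in\Ind\sigma$ be a unit vector. Put $F(g)=f(g)^\sharp$ and
$F_0(g)=\tr(\sigma(v)F(g))$. Then $F\in\Ind(\sigma\otimes\bar\sigma)$ and
$\overline{F_0}\in\Ind\psi$. Both have energy at most $9\cE(f)$, by
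\eqref{eq:sharp}. If $\|F_0\|^2\geq1/2$, then $\gap(\psi)\leq18\cE(f)$. Otherwise
\[
\|\sigma(v)F\sigma(v)^{-1}-F\|^2=2-2\|F_0\|^2\geq1.
\]
So the component of $F$ along the constituents $\sigma'$ has squared norm at
least $1/4$, and $\gap(\sigma')\leq36\cE(f)$ for one of them.
\end{proof}

Now let $H$ be the free group on $u_1,\ldots,u_{100}$, and put
\[
H_0=H,\qquad H_{i+1}=H_i^p[H_i,H_i],\qquad V_i=H_i/H_{i+1},\qquad r_i=\dim V_i.
\]
Let $\Omega_i$ be the space of alternating forms on $V_i$. Commutators identify
$\bigwedge^2V_i$ with $H_{i+1}/H_i^p\gamma_3H_i$, so we may regard $\Omega_i$ as a
subspace of $V_{i+1}^*$. In the next statement the energy refers to
$u_1,\ldots,u_{100}$. The proof uses the rounding from the magnetic Cheeger
inequality \cite{LLPP} and a count of connected subgraphs as in \cite{BL}.

\begin{proposition}[Random flux]\label{prop:flux}
There is $C_0=C_0(p)$ with the following property. Let $i\geq1$,
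$\alpha\in V_{i+1}^*$, and let $\phi$ be a nonnegative function on $H/H_{i+1}$. For each
$\omega\in\Omega_i$, let $f_\omega$ lie in a multiple of
$\Ind_{H_{i+1}}^H\ee(\alpha+\omega)$ and satisfy $\|f_\omega(w)\|\leq\phi(w)$ for all
$w\in H$. Then, with $s_i=2^{2^{i-1}-1}$,
\[
\EE_\omega\|f_\omega\|^2\leq C_0\,\EE_\omega\cE(f_\omega)+C_0\,2^{-s_i}\|\phi\|^2.
\]
\end{proposition}

\begin{proof}
Consider the Cayley graph of $H/H_i$, with edges $(y,u_jy)$. Its cycle space over
$\Fp$ is $V_i$. For a subgraph $\cT$, let $Z(\cT)\leq V_i$ be its cycle space.
Call $\cT$ \emph{dense} if it is connected and has at least $90$ times as many
edges as vertices.

A reduced closed path with zero homology class uses each of its edges at least
twice. So the girth at least doubles from $H/H_j$ to $H/H_{j+1}$, and our graph
has girth at least $2^i$. A dense subgraph contains a subgraph of minimal degree
at least $3$. It therefore has at least $s_i$ vertices.

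\emph{Step 1: linear characters.} For $\psi\in V_i^*$, let $\mathrm{Fl}(\psi)$ be the
set of vertices lying in a dense subgraph $\cT$ with $\psi(Z(\cT))=0$. We claim
that, for some $C=C(p)$,
\begin{equation}\label{eq:linear}
\|f\|^2\leq C\cE(f)+C\|\one_{\mathrm{Fl}(\psi)}f\|^2
\qquad\bigl(f\in\Ind_{H_i}^H\ee(\psi)\bigr).
\end{equation}
Subtracting $\one_{\mathrm{Fl}(\psi)}f$, we may assume that $f$ vanishes on
$\mathrm{Fl}(\psi)$. For $t>0$ and a complex number $\zeta$ of modulus one, let
$U_t=\{|f|^2>t\}$, and round the phase of $\zeta f(w)$ to the nearest $p$th root of
unity. Keep an edge from $wH_i$ to $u_jwH_i$ if both ends lie in $U_t$ and $w$ and
$u_jw$ have the same rounded phase. Then $\psi$ vanishes on the cycles of the
kept graph, so none of its components is dense. Hence at least $10|U_t|$ of the
edges starting in $U_t$ are discarded.

Integrate over $t$ and average over $\zeta$. An edge with values $a,b$ at its
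ends contributes at most $p|a-b|(|a|+|b|)$. By Cauchy--Schwarz,
$10\|f\|^2\leq20p\,\cE(f)^{1/2}\|f\|$, which proves \eqref{eq:linear}.

\emph{Step 2: a fixed flux.} Let $F$ lie in a multiple of
$\Ind_{H_{i+1}}^H\ee(\omega)$. View it in $\Ind_{H_i}^H\sigma$, where $H_{i+1}$ acts in
$\sigma$ by the scalars $\ee(\omega)$. Then $\sigma\otimes\bar\sigma$ is a sum of
characters of $V_i$. Write $\rk_\cT\omega$ for the rank of $\omega$ on $Z(\cT)$.

On the preimage of $Z(\cT)$, every irreducible constituent of $\sigma$ has
dimension $p^{\rk_\cT\omega/2}$. Average $u^\sharp$ over $Z(\cT)$. The result is a
positive operator of trace $\|u\|$, and each of its eigenvalues has at least this
multiplicity. So the component of $u^\sharp$ along the characters vanishing on
$Z(\cT)$ has squared norm at most $p^{-\rk_\cT\omega/2}\|u\|^2$. Applying
\eqref{eq:linear} to all components of $F^\sharp$ gives
\begin{equation}\label{eq:fixedflux}
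\|F\|^2\leq9C\cE(F)+C\|\delta_\omega^{1/2}F\|^2,
\qquad
\delta_\omega(y)=\sum_{\text{dense }\cT\ni y}p^{-\rk_\cT\omega/2}.
\end{equation}

At most $(200^2\cdot2^{100})^s$ connected subgraphs with $s$ vertices contain a
given vertex. If such a subgraph is dense, then $\dim Z(\cT)\geq89s+1$. Now
$\EE_\omega p^{-\rk_\cT\omega}$ is the probability that a random vector of $Z(\cT)$
lies in the radical of a random alternating form, so it is at most $2p^{-89s}$.
Hence, for every $y$,
\begin{equation}\label{eq:weight}
\EE_\omega\delta_\omega(y)\leq\sum_{s\geq s_i}2\,(200^2\cdot2^{100}\cdot7^{-44})^s\leq2^{-s_i}.
\end{equation}

\emph{Step 3: removing $\alpha$.} Put $m(w)^2=\EE_\omega\|f_\omega(w)\|^2$ and
\[
F_{\omega,\omega'}=f_{\omega+\omega'}\otimes\overline{f_{\omega'}}\,/\,m.
\]
This vector lies in a multiple of $\Ind\ee(\omega)$. Apply \eqref{eq:sharp} to the
vectors $(f_\omega(w))_\omega$. It gives $\EE\|F_{\omega,\omega'}\|^2=\EE\|f_\omega\|^2$ and
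$\EE\cE(F_{\omega,\omega'})\leq9\,\EE\cE(f_\omega)$. Also
$\EE_{\omega'}\|F_{\omega,\omega'}(w)\|^2\leq\phi(w)^2$ for all $\omega$ and $w$. Average
\eqref{eq:fixedflux} over $\omega,\omega'$ and use \eqref{eq:weight}. The result
follows with $C_0=81C$.
\end{proof}

\section{The arithmetic input}

Let $\Tr$ denote the trace from a finite field to $\Fp$. The \emph{reduction} of a
polynomial $F$ is obtained by repeatedly replacing a nonconstant term $c^pm^p$ by
$cm$. This does not change the function $\Tr F$. We need Weil's bound in the
following standard form.

\begin{lemma}\label{lem:weil}
Let $F\in\mathbb F_q[x_1,\ldots,x_N]$ have degree at most $D$ and nonconstant
reduction. Then $|\EE_x\ee(\Tr F(x))|\leq2D/\sqrt q$.
\end{lemma}

\begin{proof}
For $N=1$ the bound $D/\sqrt q$ is Weil's \cite[Theorem~5.38]{LN}. In general,
assume that $F$ is reduced and $D\leq\sqrt q$. After renumbering,
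$F=\sum_lc_l(x')x_1^l$ with $c_k\neq0$ for some $k$ prime to $p$. Let $J$ be maximal
with $p^J\leq D$, and put $c=\sum_{j\leq J}c_{kp^j}^{\,p^{J-j}}$. For fixed $x'$, the
value $c(x')$ is the $p^J$th power of the coefficient of $x_1^k$ in the reduction of
$F(\cdot,x')$.

For $j\geq1$ no monomial of $c_{kp^j}$ is a $p$th power, so nothing cancels the summand
$c_k^{p^J}$. Thus $c\neq0$ and $\deg c\leq D^2$. So $c(x')=0$ with probability at most
$D^2/q$, and Weil's bound applies to every other $x'$.
\end{proof}

We now fix the parameters. Put $n_0=r_2^2$ and
\[
n_{i+1}=2^{n_i},\qquad P_i=p^{2n_i},\qquad K_i=\mathbb F_{P_i^3},\qquad
a_i=6n_{i+1},\qquad\beta_i=2^{-n_i}.
\]
Since $p^{r_j}\leq r_{j+1}\leq r_jp^{r_j}$, induction gives $n_i\geq r_{i+2}^2$. Hence
\begin{equation}\label{eq:thin}
p^{r_{i+1}^2}\leq2^{\sqrt{n_i}}.
\end{equation}
For polynomials over $K_i$ of degree at most $2a_iP_i$, the bound in
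Lemma~\ref{lem:weil} is at most $\beta_i$. We often omit the index $i$, and then write a
superscript $+$ for the index $i+1$.

Let $\cP\subset K[x_1,\ldots,x_a]$ consist of the polynomials of degree less than
$2P$ in each variable, and let $\Lambda=\Hom_K(\cP,K)$. The additive group $K^a$
acts on $\Lambda$ by $(tv)(F)=v(F(\cdot-t))$. The trace identifies $\Lambda^*$ with
$\cP$. Put
\[
Q=Q'\times Q'',\qquad M=M'\oplus M'',
\]
where $Q',Q''$ are copies of $K^a$ and $M',M''$ are copies of $\Lambda\otimes K^+$.
The group $Q'$ acts on $M'$ through $\Lambda$ and trivially on $M''$, and
symmetrically for $Q''$. The action of $Q$ on $M$ is $K^+$-linear.

Let $I$ be the augmentation ideal of $\Fp[Q]$, and put
\[
Y=M/IM=Y'\oplus Y'',\qquad A=Q\oplus Y\oplus\Fp.
\]
Here $Y'\cong Y''\cong K\otimes K^+$. The last summand of $A$ is needed only in
Section~7. Let $z:A\to Q$ and $y:A\to Y$ be the projections.

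Let $\mathcal L$ be the space of linear maps $\mu:K^+\to A^+$ such that $z\mu$ is
$K^+$-linear. We have $\dim A^+=144n_{i+1}n_{i+2}+1$, so
$\dim\mathcal L\leq n_{i+2}^3\leq\binom a{a/2}$. Choose a spanning family $(\mu_b)$ of
$\mathcal L$, indexed by the vectors $b\in\{0,1\}^a$ of weight $a/2$. Define
$\rho:M\to A^+$, on each of $M'$ and $M''$, by
\[
\rho(v\otimes\kappa)=\sum_b\Tr\bigl(v(\phi_b)\bigr)\,\mu_b(\kappa),
\qquad
\phi_b=\prod_{s=1}^ax_s^{P-1+Pb_s}.
\]
The map $z\rho$ is $K^+$-linear. To $m\in M$ we attach the function
\[
\widehat m:Q\to A^+,\qquad\widehat m(t)=\rho(t^{-1}m).
\]
Let $\nu\in\{0,\ldots,P-1\}^a$ and $\bar\nu_s=P-1-\nu_s$. Since $P$ is a power of $p$,
\begin{equation}\label{eq:coeff}
\text{the coefficient of $x^{\nu+Pb}$ in $\phi_{b'}(x+t)$ is }\ \pm\delta_{bb'}\,t^{\bar\nu}.
\end{equation}

Let $\cC\leq\Fp^Q$ be spanned by the functions $\Tr F(t')$ and $\Tr F(t'')$, where $F$
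has degree less than $P$ in each variable. It contains the constants. By
interpolation, every function on the subgroup $\mathbb F_P^a$ of $Q'$ extends to an
element of $\cC$.

\begin{lemma}\label{lem:code}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every element of $\cC\otimes A^+$ is $\widehat m$ for some $m\in I^7M$.
\item For $c\geq6$, the products of $c$ elements of $\cC$ span $\Fp^Q$.
\item Let $E$ be a finite $p$-group with Frattini quotient $\bar E$. If the image of
$\Delta\leq E^Q$ in $\bar E^Q$ contains $\cC\otimes\bar E$, then
$\gamma_c\Delta=(\gamma_cE)^Q$ for all $c\geq6$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The annihilator of $I^7\Lambda$ consists of the polynomials whose sevenfold
differences vanish. No monomial of such a polynomial involves seven variables.
Indeed, the sum of the terms divisible by seven given variables is, at each point,
a sevenfold difference. So the functional $v$ that extracts the coefficient of
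$x^{\nu+Pb}$ lies in $I^7\Lambda$, as does $kv$ for $k\in K$. By \eqref{eq:coeff},
$kv\otimes\kappa$ gives the function $\pm\Tr(kt^{\bar\nu})\mu_b(\kappa)$. These functions
span $\cC\otimes A^+$.

(ii) The space $\cC\otimes K$ contains $F$, $F^P$ and $F^{P^2}$ for every $F$ in the
definition of $\cC$. Every exponent below $|K|$ has three digits in base $P$. So
triple products span the functions of $t'$, and likewise those of $t''$.

(iii) Modulo $(\gamma_cE)^p\gamma_{c+1}E$, a commutator of weight $c$ is a multilinear
function on $\bar E$. By (ii), $\gamma_c\Delta$ maps onto the Frattini quotient of
$(\gamma_cE/\gamma_{c+1}E)^Q$, hence onto this group. Now use descending induction
on $c$.
\end{proof}

A random vector $\lambda$ is \emph{$\beta$-biased} if $|\EE\,\ee(\chi(\lambda))|\leq\beta$ for
every functional $\chi\neq0$. It then lies in a given subspace of index $n$ with
probability at most $1/n+\beta$.

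Let $M^\circ$ be the quotient of $M'$ obtained by restricting the elements of
$\Lambda$ to the polynomials in $x_1$ of degree less than $P$.

\begin{lemma}\label{lem:bias}
Let $V\leq M'$ be a subspace that injects into $M^\circ$. For uniformly random
$t\in Q'$, define $\lambda\in\Hom(V,A^+)$ by $\lambda(m)=\widehat m(t)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $0\neq m\in V$, the vector $\lambda(m)$ is $\beta$-biased.
\item If a functional $\Psi$ on $\Hom(V,A^+)$ does not vanish on $\Hom(V,\ker z)$,
then $|\EE\,\ee(\Psi(\lambda))|\leq\beta$.
\end{enumerate}
The same holds for $M''$ and $Q''$.
\end{lemma}

\begin{proof}
In both cases we study a sum $\sum_k\chi_k(\lambda(m_k))$ with the $m_k$ independent. It
equals $\Tr F(t)$, where
\[
F(t)=\sum_bv_{\mu_b}\bigl(\phi_b(\cdot+t)\bigr),
\qquad
v_\mu=\sum_k(1\otimes\chi_k\mu)(m_k)\in\Lambda.
\]
We claim that $v_\mu(x_1^j)\neq0$ for some $\mu\in\mathcal L$ and $j<P$. In (i) there is
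one summand, and $\chi\mu$ runs through all functionals on $K^+$, because evaluation
at any $\kappa\neq0$ maps $\mathcal L$ onto $A^+$. In (ii), choose $u\in\ker z$ with some
$\chi_k(u)\neq0$, and let $\mu$ run through the maps $K^+\to\Fp u$. In both cases the
claim follows from the injectivity of $V\to M^\circ$.

By linearity we may take $\mu=\mu_b$. Apply \eqref{eq:coeff} with $x$ and $t$
interchanged. It shows that $F$ contains the monomial $t^{\nu+Pb}$ with
$\bar\nu=(j,0,\ldots,0)$. Its exponent of $t_2$ is $P-1$ or $2P-1$. So it is not a $p$th
power, and no $p^l$th power of it with $l\geq1$ lies in $\cP$. It therefore survives
reduction, and Lemma~\ref{lem:weil} applies.
\end{proof}

The \emph{degree} of $0\neq\xi\in M^*$ is the largest $k$ with $\xi(I^kM)\neq0$. If
$\zeta\in M^*$ vanishes on $I^2M$, it defines a bilinear form
$\zeta^\flat(t,m)=\zeta((t-1)m)$ on $Q\times Y$. For $\xi$ of degree $k\geq2$, put
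\[
\Theta(\xi)=\{\zeta^\flat:\zeta\in I^{k-1}\xi\}.
\]

\begin{lemma}\label{lem:forms}
We have $|\Theta(\xi)|\geq P$, and $p^{\rk\theta}\geq P$ for every nonzero
$\theta\in\Theta(\xi)$.
\end{lemma}

\begin{proof}
The module $M^*$ is a sum of copies of $\cP$. If $\zeta$ has degree one, then
$t\mapsto(t-1)\zeta$ is a nonzero additive map whose coordinates are polynomials in
$\cP$. Restricted to a suitable coordinate line, it has fewer than $2P$ zeros. So it
takes at least $P^3/2P\geq P$ values, which is the second assertion.

Now choose $\zeta\in I^{k-2}\xi$ and $t_0\in Q$ such that $(t_0-1)\zeta$ has degree one.
Then $t\mapsto(t-1)(t_0-1)\zeta$ takes at least $P$ values. Hence so does
$t\mapsto((t-1)\zeta)^\flat$.
\end{proof}

\section{Portraits and regular vertices}

Let $N_i$ be the free nilpotent Lie algebra of class $5$ on the space $M_i$, with the
Campbell--Hausdorff product. Since $p>5$, this is a relatively free group of class
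$5$ and exponent $p$. Its abelianization is $M_i$, and $Q_i$ acts on it. Put
\[
B_i=N_i\rtimes Q_i.
\]
Then $B_i^{\mathrm{ab}}=Q_i\oplus Y_i$. For $c\geq2$, the group $\gamma_cB_i$ lies in $N_i$
and maps onto $I^{c-1}M_i$. A group of class less than $p$ generated by elements of
order $p$ has exponent $p$; this applies to $B_i/\gamma_6B_i$.

Choose $m_j\in M_i'\cup M_i''$ lifting a basis of $Y_i$. For each $j$, choose
$t_j\neq0$ in the factor of $Q_i$ that acts trivially on the summand containing $m_j$.
Then $m_jt_j$ has order $p$. Let $t_*\in Q_i'$ be the last coordinate vector. Let $\sF_i$
be free of rank $\dim A_i$, and let
\[
\varepsilon_i:\sF_i\twoheadrightarrow B_i
\]
send the free generators to a basis of $Q_i$, to the $m_jt_j$, and to $t_*$. Put
$W_i=\sF_i^p\gamma_6\sF_i$. Identify $(\sF_i/W_i)^{\mathrm{ab}}$ with $A_i$ so that
$\varepsilon_i$ induces $(z,y)$. Fix a homomorphism
$\widetilde\rho_i:N_i\to\sF_{i+1}/W_{i+1}$ that induces $\rho_i$.

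For $b\in B_i$ with image $\bar b\in Q_i$, and for $t\in Q_i$, put
$b|_t=(\bar b+t)^{-1}\,b\,t\in N_i$. Then $(bb')|_t=b|_{\bar b'+t}\,b'|_t$. So the elements
$\widetilde\rho_i(b|_t)$ are the coordinates of a homomorphism
\[
\varrho_i:B_i\longrightarrow(\sF_{i+1}/W_{i+1})\wr Q_i.
\]

Consider the rooted tree with levels $X_0=\{x_0\}$ and $X_{i+1}=X_i\times Q_i$. A
\emph{portrait} $g$ assigns a label $g_x\in B_i$ to each $x\in X_i$, for all $i$. Portraits
act on the tree and form a pro-$p$ group, by the rules
\[
g(x,t)=(gx,\bar g_x+t),\qquad(gh)_x=g_{hx}h_x.
\]
Let $G$ be the closed subgroup defined by the conditions
\begin{equation}\label{eq:portrait}
g_{(x,t)}\equiv\varepsilon_{i+1}\widetilde\rho_i(g_x|_t)\pmod{\gamma_6B_{i+1}}
\qquad(x\in X_i,\ t\in Q_i).
\end{equation}
If $g_x\in N_i$ has image $m\in M_i$, then $g_{(x,t)}$ has the same image in
$B_{i+1}^{\mathrm{ab}}$ as $\widehat m(t)$. Labels on the first few levels that satisfy
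\eqref{eq:portrait} always extend to an element of $G$.

For $i\geq1$, let $L_i\triangleleft G$ consist of the elements whose labels are trivial
on the levels below $i-1$ and lie in $\gamma_8B_{i-1}$ on level $i-1$. It fixes $X_i$. By
Lemma~\ref{lem:code}(i), its labels at any one vertex of $X_i$ exhaust $B_i$. In
particular, $G$ is transitive on each level.

\begin{lemma}\label{lem:branch}
For $c\geq6$, the elements of $\gamma_cL_i$ have trivial labels on the levels
$0,\ldots,i-1$, and their labels on level $i$ exhaust $(\gamma_cB_i)^{X_i}$. The Frattini
quotient of $G$ is $B_0^{\mathrm{ab}}$.
\end{lemma}

\begin{proof}
The labels on level $i-1$ are trivial because $N_{i-1}$ has class $5$. The assertion
about level $i$ follows from Lemma~\ref{lem:code}(i) and (iii), applied at each vertex of
$X_{i-1}$. Now truncate $G$ at level $i$. The kernel of the further truncation at level
$i-1$ is $(\gamma_6B_i)^{X_i}$, and we have just seen that it lies in the commutator
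subgroup. The last assertion follows by induction.
\end{proof}

Put $d=\dim B_0^{\mathrm{ab}}$. \emph{Until the end of Section~6, $S$ is an arbitrary
set of $d$ topological generators of $G$, the energy refers to $S$, and all constants
are independent of $S$.}

Suppose that a homomorphism $H\to G$ is given. By induction $H_i$ fixes $X_i$. So for
$x\in X_i$, the map $w\mapsto w_x$ induces a linear map
\[
\lambda_x:V_i\longrightarrow B_i^{\mathrm{ab}}=Q_i'\oplus Q_i''\oplus Y_i'\oplus Y_i''.
\]
Moving $x$ within its $H$-orbit changes $\lambda_x$ only by an automorphism of $V_i$.

\begin{definition}
A vertex $x\in X_i$ is \emph{regular} if its ancestors are regular and $\lambda_x$
remains injective after each of the following four projections: to the first
$K_i$-coordinate of $Q_i'$, to that of $Q_i''$, to $Y_i'$, and to $Y_i''$.
\end{definition}

Every element of $B_0^{\mathrm{ab}}$ is represented by a word of length at most $pd$ in
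$S$. We send $u_1,\ldots,u_{100}$ to such words, chosen so that the root is regular.

For a bilinear form $\theta$ on $Q_i\times Y_i$, define $\lambda_x^*\theta\in\Omega_i$ by
\[
\lambda_x^*\theta(w,w')=\theta(z\lambda_xw,y\lambda_xw')-\theta(z\lambda_xw',y\lambda_xw).
\]

\begin{proposition}\label{prop:regular}
Let $x\in X_i$ be regular, and let $\xi\in M_{i+1}^*$ have degree at least $2$. All but a
proportion $\beta_i^{1/3}$ of the children $x'$ of $x$ are regular and satisfy
$\lambda_{x'}^*\Theta(\xi)=\Omega_{i+1}$.
\end{proposition}

\begin{proof}
We first show that $w\mapsto w_x$ embeds $V=V_{i+1}$ in $M^\circ$. Consider the
homomorphism $H_i\to M^\circ\rtimes K$. By regularity, the image $Z$ of $H_i$ in $K$ is
isomorphic to $V_i$. By \eqref{eq:thin}, $|Z|$ divides $P$.

The polynomials in $x_1$ of degree less than $|Z|$ form the regular $K[Z]$-module.
Multiplying by powers of the invariant polynomial $\prod_{t\in Z}(x_1-t)$, we see that
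those of degree less than $P$ form a free module. So $M^\circ$ is free over the local
ring $\Fp[Z]$. The $M^\circ$-components of a free basis of $H_i$ are independent in $Y'$,
and hence belong to an $\Fp[Z]$-basis of $M^\circ$. By the Magnus embedding theorem,
the kernel of $H_i\to M^\circ\rtimes K$ is $H_{i+1}^p[H_{i+1},H_{i+1}]=H_{i+2}$, as required.

The same argument applies to $M''$. So for a random child $x'$, the map $\lambda_{x'}$ is
induced by $\lambda'+\lambda''$, where $\lambda',\lambda''\in\Hom(V,A_{i+1})$ are independent
and satisfy Lemma~\ref{lem:bias}. By part (i) of that lemma and a union bound over
$V$, the child fails to be regular with probability at most $8p^{r_{i+1}}\beta_i$.

For the second property we use, as in \cite{BV}, that a sum of two independent
small-bias variables controls quadratic statistics. Fix a basis $(w_k)$ of $V$, a
nonzero alternating matrix $c=(c_{kl})$, and $0\neq\theta\in\Theta(\xi)$. Consider the
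quadratic form
\[
q_{c,\theta}(\lambda)=\sum_{k,l}c_{kl}\,\theta(z\lambda w_k,y\lambda w_l),
\]
and let $b$ be its polar form. Let $\delta$ be the difference of two independent copies
of $\lambda'$. By Cauchy--Schwarz,
\[
\bigl|\EE\,\ee(q_{c,\theta}(\lambda'+\lambda''))\bigr|^2
\leq\EE_\delta\bigl|\EE_{\lambda''}\ee(b(\delta,\lambda''))\bigr|.
\]
Choose $l$ with $w=\sum_kc_{kl}w_k\neq0$. The functional $b(\delta,\cdot)$ is nonzero on
$\Hom(V,\ker z)$ unless $\theta(z\delta w,\cdot)=0$. By Lemmas~\ref{lem:bias}(i) and
\ref{lem:forms}, this exception has probability at most $P_{i+1}^{-1}+\beta_i$. So by
Lemma~\ref{lem:bias}(ii) the right side is at most $3\beta_i$.

Averaging over $\theta$, we find that $q_{c,\theta}(\lambda'+\lambda'')$ vanishes for all
$\theta\in\Theta(\xi)$ with probability at most $P_{i+1}^{-1}+\sqrt{3\beta_i}$. If
$\lambda_{x'}^*\Theta(\xi)\neq\Omega_{i+1}$, this happens for some $c$. There are fewer than
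$p^{r_{i+1}^2}$ choices of $c$. By \eqref{eq:thin}, the total probability of failure is at
most $11\cdot2^{\sqrt{n_i}}\beta_i^{1/2}\leq\beta_i^{1/3}$.
\end{proof}

\section{Deep characters}

We use three finite quotients of $G$: its images
\[
G_i\leq B_i\wr\Sym(X_i),\qquad
\bar G_i\leq(M_i\rtimes Q_i)\wr\Sym(X_i),\qquad
\Pi_i\leq\Sym(X_i).
\]
The first two record the labels on level $i$. By \eqref{eq:portrait}, $\Pi_{i+2}$ is a
quotient of $\bar G_i$. Also $\bar G_i$ contains $(I^7M_i)^{X_i}$, the image of $L_{i+1}$.
The aim of this section is the following.

\begin{proposition}\label{prop:deep}
There is $c_0>0$ such that, for all $i$, every representation of $\bar G_i$ without
nonzero $(I^7M_i)^{X_i}$-invariant vectors has gap at least $c_0$.
\end{proposition}

We regard functions on quotients as functions on $G$. Fix a ray $x_0,x_1,\ldots$ in
the tree. Let $D_i\leq\bar G_i$ be the copy of $I^7M_i$ at $x_i$, and let
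$\cD_i\leq L^2(\bar G_i)$ consist of the functions with mean zero on every coset $gD_i$.
The conjugates of $D_i$ generate $(I^7M_i)^{X_i}$. So it suffices to bound the gap of
$\cD_i$.

For $\xi=(\xi_x)\in(M_i^*)^{X_i}$, let $\pi_\xi\leq L^2(\bar G_i)$ be induced from the
character $\ee(\xi)$ of $\bar G_i\cap M_i^{X_i}=\ker(\bar G_i\to\Pi_{i+1})$. Call $\xi$
\emph{deep} if $\deg\xi_{x_i}\geq7$. The space $\cD_i$ is an orthogonal sum of spaces
$\pi_\xi$ with $\xi$ deep. Each $\pi_\xi$ is stable under multiplication by functions
on $\Pi_{i+1}$.

A subset of $G$ is \emph{$(j,\eta)$-sparse} if it is the preimage of a subset of
$\bar G_j$ that contains at most a proportion $\eta$ of each coset $gD_j$. The group
$D_{j-2}$ fixes $x_{j-1}$ and is transitive on its children. So if $Z\subset X_j$
contains at most a proportion $\eta$ of the children of each vertex, then
$\{g:gx_j\in Z\}$ is $(j-2,\eta)$-sparse. Put
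\[
R_j=\{g\in G:gx_j\text{ is regular}\},\qquad E_j=R_{j-1}\setminus R_j,\qquad
\eta_j=\exp(-4^{j^2}).
\]
Then $R_0=G$. By Proposition~\ref{prop:regular}, every $R_j$ has measure at least
$99/100$, and $E_j$ is $(j-2,\eta_j)$-sparse for large $j$.

\begin{lemma}\label{lem:local}
There is a constant $C_1$ such that the following holds for all large $i$. Let
$\xi\in(M_i^*)^{X_i}$ be deep and $f\in\pi_\xi$. There are an $(i-1,\eta_i)$-sparse set $E$
and an $(i-2,\eta_i)$-sparse set $E'$, both pulled back from $\Pi_{i+1}$, such that
\[
\|\one_{R_i}\chi f\|^2\leq C_1\cE(\chi f)+\eta_i\|f\|^2
\]
for every $\chi:\Pi_{i+1}\to[0,1]$ that vanishes on $E\cup E'$.
\end{lemma}

\begin{proof}
Write $D=D_{i-1}$ and choose lifts of its elements to $G$. The function $|f|$ factors
through $\Pi_{i+1}$. Put $m(g)^2=\EE_{h\in D}|f(gh)|^2$ and
\[
E=\{|f|^2>m^2/\eta_i\},\qquad
E'=\{g\in R_i:\lambda_{gx_i}^*\Theta(\xi_{x_i})\neq\Omega_i\}.
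\]
These sets are sparse as stated, by Markov's inequality and
Proposition~\ref{prop:regular}.

Fix $g\in R_i\setminus E'$. For $h\in D$ define $f_h(w)=(\chi f)(wgh)$ for $w\in H$. Then
$|f_h(w)|^2\leq m(wg)^2/\eta_i$, and $f_h\in\Ind_{H_{i+1}}^H\ee(\alpha_h)$, where
\[
\alpha_h(w)=\xi(h^{-1}g^{-1}wgh)\qquad(w\in H_{i+1}).
\]
Let $\Sigma\leq V_{i+1}^*$ be spanned by the differences $\alpha_h-\alpha_1$. We make two
observations.

First, \emph{each element of $\alpha_1+\Sigma$ equals $\alpha_h$ for at most
$2|D|/|\Sigma|$ elements $h$.} The element $h$ acts on the coordinate $(x_{i-1},t)$ of
$M_i^{X_i}$ by the translation $z\widehat h(t)\in Q_i$, and trivially on the other
coordinates. These translations are $K_i$-linear functions of $h$. So for fixed $w$,
the function $h\mapsto\alpha_h(w)$ is the trace of a polynomial of degree at most
$2a_iP_i$ on the $K_i$-space $D$. It is nonconstant unless $\Sigma$ annihilates $w$. By
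Lemma~\ref{lem:weil}, $\alpha_h-\alpha_1$ is a $\beta_i$-biased element of $\Sigma$. Since
$|\Sigma|\beta_i\leq1$ by \eqref{eq:thin}, Fourier inversion gives the claim.

Second, \emph{$\Sigma$ contains $\Omega_i$.} Let $J$ be the augmentation ideal of
$\Fp[D]$. The translations define a map $\Fp[D]\to\Fp[Q_i]^{Q_{i-1}}$. By
Lemma~\ref{lem:code}(i) and (ii), $J^c$ maps onto $(I^c/I^{c+1})^{Q_{i-1}}$ for $c\geq6$.
Hence $J^6$ maps onto $(I^6)^{Q_{i-1}}$. Let $k=\deg\xi_{x_i}\geq7$. It follows that
$\Sigma$ contains the character
\[
w\longmapsto\zeta\bigl((g^{-1}wg)_{x_i}\bigr)
\]
for every $\zeta\in I^{k-1}\xi_{x_i}$. This character is computed in the group
$(M_i/I^2M_i)\rtimes Q_i$, which has class two and exponent $p$. So it lies in
$\Omega_i$, and evaluation on commutators shows that it is
$\pm\lambda_{gx_i}^*\zeta^\flat$. As $g\notin E'$, the claim follows.

For $\alpha\in\alpha_1+\Sigma$, let $f_\alpha$ be $(|\Sigma|/|D|)^{1/2}$ times the direct sum
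of the $f_h$ with $\alpha_h=\alpha$. By the first observation,
$\|f_\alpha(w)\|^2\leq2m(wg)^2/\eta_i$. By the second, we may apply
Proposition~\ref{prop:flux} on each coset of $\Omega_i$ in $\alpha_1+\Sigma$. We obtain
\[
\EE_h\|f_h\|^2\leq C_0\,\EE_h\sum_{j=1}^{100}\|u_jf_h-f_h\|^2
+2C_0\,2^{-s_i}\eta_i^{-1}\,\EE_w\,m(wg)^2.
\]
Integrate over $g\in R_i\setminus E'$. This set is invariant under $H$ on the left and under
the lifts of $D$ on the right. The $u_j$ have length at most $pd$, and
$2C_02^{-s_i}\leq\eta_i^2$ for large $i$. The lemma follows with $C_1=100(pd)^2C_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:deep}]
For $l\leq j$, let $[j,l;C,\delta]$ denote the assertion that, for every $S$,
\[
\|\one_{R_l}f\|^2\leq C\cE(f)+\delta\|f\|^2\qquad(f\in\cD_j).
\]
It is enough to check it on each deep $\pi_\xi$. It implies that for every
$(j,\eta)$-sparse set $E$, with $\eta\leq1$,
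\begin{equation}\label{eq:sparse}
\|\one_{R_l\cap E}f\|^2\leq C\cE(f)+(\delta+3\sqrt\eta)\|f\|^2\qquad(f\in L^2(G)).
\end{equation}
To see this, replace $f$ by its root mean square over the fibres of $G\to\bar G_j$. This
preserves both norms and does not increase the energy. Then write $f=f_0+f_1$, with $f_0$
right $D_j$-invariant and $f_1\in\cD_j$. We have
$\|\one_{R_l\cap E}f\|\leq\sqrt\eta\|f\|+\|\one_{R_l}f_1\|$ and $\cE(f_1)\leq\cE(f)$, which
gives \eqref{eq:sparse}.

The same argument on the finite transitive set $X_k$, with $f_0$ constant, gives a
constant $C(k)$ such that
\begin{equation}\label{eq:irregular}
\|\one_{G\setminus R_k}f\|^2\leq C(k)\cE(f)+\tfrac3{10}\|f\|^2\qquad(f\in L^2(G)).
\end{equation}

\emph{Step 1: a crude bound.} Let $b_i$ be the least number, not smaller than $C_1$,
such that $[j,0;b_i,0]$ holds for all $j\leq i$. It is finite, because each $\bar G_j$ is
finite. Fix a large $k$. For $i>k$ and $f$ in a deep $\pi_\xi$, apply
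Lemma~\ref{lem:local} with $\chi=1-\one_{E\cup E'}$. We have
$\cE(\chi f)\leq2\cE(f)+8d\|\one_{E\cup E'}f\|^2$ and
\[
\|f\|^2\leq\|\one_{G\setminus R_k}f\|^2+\sum_{k<j\leq i}\|\one_{E_j}f\|^2
+\|\one_{E\cup E'}f\|^2+\|\one_{R_i}\chi f\|^2.
\]
By \eqref{eq:sparse} and \eqref{eq:irregular}, the right side is at most
$O(ib_{i-1})\cE(f)+\frac12\|f\|^2$. Thus $b_i=O(ib_{i-1})$, and so $b_i\leq2^{i^2}$ for large
$i$.

\emph{Step 2: cutting without a multiplicative loss.} Put $\ell_i=2^{i^2}$. Now choose
$k$ so large that, with $C=b_k$ and
\[
\nu_i=3dC\ell_i^{-2}+3\bigl((2d+1)^{\ell_i}\eta_i\bigr)^{1/2},
\]
we have $\sum_{i>k}(\nu_i+\eta_i)\leq1/20$. This is possible by Step~1.

Let $i>k$, and let $E$ be $(j,\eta_i)$-sparse. Using the word distance for left
multiplication by $S^{\pm1}$, put
\[
\vartheta=\tfrac\pi2\min\{1,\operatorname{dist}(\cdot,E)/\ell_i\},\qquad
\chi=\sin\vartheta,\qquad\chi'=\cos\vartheta.
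\]
Then $\chi$ vanishes on $E$, and $\chi'$ is supported in a
$(j,(2d+1)^{\ell_i}\eta_i)$-sparse set. Expanding the squares on each edge gives the
IMS localization inequality (see \cite[Section~3.1]{CFKS})
\[
\cE(\chi f)+\cE(\chi'f)\leq\cE(f)+3d\ell_i^{-2}\|f\|^2.
\]
So if $[j,j;C,\delta]$ holds, then \eqref{eq:sparse} yields
\begin{equation}\label{eq:cut}
\|\one_{R_j}\chi'f\|^2\leq C\cE(f)-C\cE(\chi f)+\delta\|\chi'f\|^2+\nu_i\|f\|^2.
\end{equation}
We call this \emph{cutting $f$ along $E$}. The piece removed is $\chi'f$, the remainder
is $\chi f$, and $|f|^2=|\chi'f|^2+|\chi f|^2$.

We claim that $[i,i;C,\delta_i]$ holds for all $i$, where
\[
\delta_i=\sum_{k<j\leq i}(2\nu_j+\eta_j)\leq\tfrac1{10}.
\]
For $i\leq k$ this is the choice of $C$. For $i>k$, let $f$ lie in a deep $\pi_\xi$, and take
$E,E'$ from Lemma~\ref{lem:local}. Cut $f$ along $E$, and cut the remainder along
$E'$. Bound the two removed pieces by \eqref{eq:cut}, using the claim for $i-1$ and $i-2$
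and the inclusions $R_i\subset R_{i-1}\subset R_{i-2}$. Bound the final remainder by
Lemma~\ref{lem:local}. Since $C_1\leq C$, the energies telescope, and the claim follows.

\emph{Step 3: the irregular vertices.} Let $i>k$ and $f\in\cD_i$. Cut successively along
$E_{k+1},\ldots,E_i$, using $\ell_j$ for $E_j$. The cutoffs are functions of $gx_i$, so all
pieces lie in $\cD_i$. Within $R_k$, the remainder after the cut along $E_j$ is supported in
$R_j$, and the piece removed by that cut is supported in $R_{j-1}\subset R_{j-2}$. Apply
\eqref{eq:cut} to the removed pieces and Step~2 to the final remainder. This gives
\[
\|\one_{R_k}f\|^2\leq C\cE(f)+\bigl(\tfrac1{10}+\tfrac1{20}\bigr)\|f\|^2.
\]
Adding \eqref{eq:irregular}, we get $\|f\|^2\leq2(C+C(k))\cE(f)$. This also holds for
$i\leq k$, by the choice of $C$.
\end{proof}

\section{Commutators and the remaining representations}

\begin{proposition}\label{prop:gap}
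There is $c>0$ such that every nontrivial irreducible representation of every $G_i$
has gap at least $c$.
\end{proposition}

Fix $i\geq1$ and write $B=B_i$, $N=N_i$. For $J\triangleleft B$, put
$U(J)=G_i\cap J^{X_i}$. This is a normal subgroup of $G_i$, and it equals $J^{X_i}$ if
$J\leq\gamma_6B$. Let $L\leq U(B)$ be the image of $L_i$. As in Lemma~\ref{lem:step},
$\gap(\sigma)$ is the gap of the representation induced from $\sigma$ to $G_i$.

\begin{lemma}\label{lem:shallow}
Let $\sigma$ be an irreducible representation of $U(B)$ that is trivial on
$U(\gamma_{n+1}B)$ and nontrivial on $\gamma_nL$. Then $\gap(\sigma)\geq36^{1-n}c_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:portrait}, $G_i/U(\gamma_2B)$ is a quotient of $\bar G_{i-1}$. So the case $n=1$
is Proposition~\ref{prop:deep}. For $n\geq2$, the group $U(\gamma_nB)$ acts by scalars.
Choose $v\in\gamma_{n-1}L$ whose image does not commute with $\sigma(L)$. Then
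$\psi(u)=\sigma(uvu^{-1}v^{-1})$ is a linear character, trivial on $U(\gamma_2B)$ and
nontrivial on $L$. Each $\sigma'$ in Lemma~\ref{lem:step} is trivial on $U(\gamma_nB)$ and
nontrivial on $\gamma_{n-1}L$. The result follows by induction.
\end{proof}

\begin{lemma}\label{lem:vertex}
Let $T$ be $B$ or $N$, let $\psi$ be a nontrivial linear character of $T$, and let
$x\in X_i$. The character $\psi_x(u)=\psi(u_x)$ of $U(T)$ satisfies
$\gap(\psi_x)\geq36^{-6}c_0$.
\end{lemma}

\begin{proof}
Recall that $L$ projects onto $B$ at $x$. So the case $T=B$ follows from
Lemma~\ref{lem:shallow}. If $T=N$, regard $\psi$ as an element of $M_i^*$, of degree $k$. If
$k\geq7$, apply Proposition~\ref{prop:deep}.

If $k\leq6$, let $\sigma$ be an irreducible constituent of $\Ind_{U(N)}^{U(B)}\psi_x$. It is
trivial on $U(\gamma_{k+2}B)$. It is nontrivial on $\gamma_{k+1}L$, because $\psi_x$ is
nontrivial on $\gamma_{k+1}L\cap U(N)$. For $k\geq1$ the latter holds since
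$\gamma_{k+1}L\leq U(N)$ projects onto $\gamma_{k+1}B$. For $k=0$, apply
Lemma~\ref{lem:code}(i) to the constant functions with values in $Y_i$. Now use
Lemma~\ref{lem:shallow}.
\end{proof}

Say that a pair $(J,J')$ of normal subgroups of $B$ is \emph{controlled} if every
irreducible representation of $G_i$ that is trivial on $U(J)$ and nontrivial on $U(J')$ has
gap bounded below, independently of $i$ and $S$. The property is preserved when $J$ is
enlarged. If $(J,J')$ and $(J',J'')$ are controlled, so is $(J,J'')$.

\begin{lemma}\label{lem:pairs}
Let $T$ be $B$ or $N$. Let $(J,J')$ be controlled, with $J\leq T$ and
$J'\leq\gamma_6B$. Then $([J,T],[J',T])$ is controlled.
\end{lemma}

\begin{proof}
Let $\pi$ be irreducible, trivial on $U([J,T])$ and nontrivial on $[J',T]^{X_i}$. Choose
an irreducible constituent $\sigma$ of $\pi|_{U(T)}$ that is nontrivial on the copy of
$[J',T]$ at some vertex $x$. Then $\pi\leq\Ind\sigma$.

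Let $n\geq1$ be maximal such that $\sigma$ is nontrivial on the copy of $[J',{}_nT]$ at $x$.
This copy acts by scalars. So for a suitable $v$ in the copy of $[J',{}_{n-1}T]$ at $x$, we
have $\sigma(uvu^{-1})=\psi_x(u)\sigma(v)$ with $\psi$ a nontrivial linear character of $T$.
The group $U(J)$ also acts by scalars in $\sigma$. Hence each $\sigma'$ in
Lemma~\ref{lem:step} is trivial on $U(J)$ and nontrivial on $U(J')$, and so is every
irreducible constituent of $\Ind\sigma'$. Lemmas~\ref{lem:step} and \ref{lem:vertex} finish
the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
By Lemmas~\ref{lem:branch} and \ref{lem:shallow}, $(\gamma_nB,\gamma_6B)$ is controlled for
each fixed $n\geq6$. By Proposition~\ref{prop:deep}, so is $(\gamma_2N,\gamma_8B)$. Hence
$(\gamma_2N,\gamma_6B)$ is controlled.

Apply Lemma~\ref{lem:pairs} nine times with $T=B$. It shows that
$([\gamma_2N,{}_9B],\gamma_{15}B)$ is controlled. By the three subgroups lemma,
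\[
[\gamma_2N,{}_9B]\leq\prod_{j=0}^9\bigl[[N,{}_jB],[N,{}_{9-j}B]\bigr]\leq J_0:=[\gamma_6B,N].
\]
So $(J_0,\gamma_6B)$ is controlled.

Suppose that $(\gamma_nN,\gamma_6B)$ is controlled. Lemma~\ref{lem:pairs} with $T=N$ shows
that $(\gamma_{n+1}N,J_0)$ is controlled, and hence so is $(\gamma_{n+1}N,\gamma_6B)$. Since
$\gamma_6N=1$, after four such steps the pair $(1,\gamma_6B)$ is controlled.

By \eqref{eq:portrait}, a representation of $G_i$ that is trivial on $U(\gamma_6B)$ factors
through $G_{i-1}$. So every nontrivial irreducible representation of $G_i$ is covered by
the bound just proved at some level, or else factors through the fixed finite group $G_0$.
\end{proof}

\section{A dense branch subgroup}

We need a finitely generated group with no finite quotients beyond those of the $G_i$. Call
a homomorphism $\varphi_i:\sF_i\to\sF_{i+1}\wr Q_i$, with image $\Delta$, \emph{admissible}
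if:
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item it lifts $\varrho_i\varepsilon_i$;
\item $\Delta$ is generated by elements of order $p$;
\item $\Delta\cap\sF_{i+1}^{Q_i}$ projects onto each coordinate and contains
$[W_{i+1},\sF_{i+1}]^{Q_i}$.
\end{enumerate}
The next proof stores many elements in one sparsely supported generator, a device due to
B.~H.~Neumann and H.~Neumann \cite{NN}.

\begin{lemma}\label{lem:admissible}
Admissible homomorphisms exist for every $i$.
\end{lemma}

\begin{proof}
Write $\sF=\sF_{i+1}$, $W=W_{i+1}$ and $Q^0=\mathbb F_P^a\leq Q'$. Let $k\leq n_{i+2}^2$ be
the rank of $\sF$. Send the generators corresponding to a basis of $Q$ to the same
elements of $Q$. The element $\varrho_i(m_jt_j)$ has order $p$ and acts freely on $Q$. So it
is conjugate to $t_j$ by an element of the base group, and it has a lift of order $p$. Use
these lifts.

Let $\Delta^-$ be the group generated so far. By Lemma~\ref{lem:code}(i) and interpolation,
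$\Delta^-\cap\sF^Q$ maps onto the Frattini quotient of $(\sF/W)^{Q^0}$. Hence
\begin{equation}\label{eq:onto}
\Delta^-\cap\sF^Q\twoheadrightarrow(\sF/W)^{Q^0}.
\end{equation}
Its projection to a coordinate, together with $k$ elements of $W$, generates $\sF$. Let
$w_1,\ldots,w_n\in W$ consist of these $k$ elements, the $p$th powers of the free
generators, and their left-normed commutators of weight six. They normally generate $W$,
and $2n\leq6k^6\leq P^{a/2-1}$.

Identify $\mathbb F_P^{a-2}\times0\leq Q^0$ with the plane over the field of order
$P^{a/2-1}$, and let $\Sigma$ be the parabola $\{(u,u^2)\}$. Each nonzero difference of
elements of $\Sigma$ occurs only once. Let $h\in W^Q$ be supported in $\Sigma$ and take each
value $w_l$ at two points. Send the last generator to $h^{-1}t_*h$. Then (A1) and (A2) hold.

The group $\Delta$ contains $g=h^{-1}t_*ht_*^{-1}$. This element is supported in
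$\Sigma\cup(\Sigma+t_*)$, with values $h(s)^{-1}$ at $s$ and $h(s)$ at $s+t_*$. Since
$Q\leq\Delta$, it follows that $\Delta\cap\sF^Q$ projects onto each coordinate.

For distinct $s,s'\in\Sigma$, the support of $g$ meets its translate by $s-s'+t_*$ only at
$s+t_*$. Taking commutators of conjugates of these two elements, we obtain at a single
coordinate the commutator of any conjugates of $h(s)$ and $h(s')^{-1}$. So
$[W,W]^Q\leq\Delta$.

Finally, by \eqref{eq:onto} there is $u\in\Delta\cap\sF^Q$ with any prescribed value modulo
$W$ at $s$, and with values in $W$ on the rest of $Q^0$. Modulo $[W,W]^Q$, the commutator
$[g,u]$ is supported at $s$. These commutators give $[W,\sF]^Q\leq\Delta$.
\end{proof}

Given an admissible sequence $(\varphi_i)$, an element $w\in\sF_0$ acts on the tree and has a
section in $\sF_i$ at each vertex of $X_i$. Applying $\varepsilon_i$ to the sections gives a
portrait, which lies in $G$ by (A1). The resulting homomorphism $\sF_0\to G$ has dense image,
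by Lemma~\ref{lem:branch}. Let $\Gamma$ be the group of tree automorphisms induced by
$\sF_0$. It is residually $p$ and transitive on each level.

Starting the construction at level $j$ gives, in the same way, a pro-$p$ group $G^{(j)}$, a
homomorphism $\sF_j\to G^{(j)}$ with dense image, and a group $\Gamma_j$ of tree
automorphisms. We have $\Gamma_0=\Gamma$ and $\Gamma_j\leq\Gamma_{j+1}\wr Q_j$.

\begin{proposition}\label{prop:quotients}
Every proper quotient of $\Gamma$ is a quotient of some $G_i$.
\end{proposition}

\begin{proof}
Put $J_j=\gamma_6\Gamma_j$. By (A2), the nilpotent quotients of $\Gamma_j$ are finite
$p$-groups, and $\Gamma_j/J_j$ has exponent $p$. So $W_j$ maps into $J_j$. We claim that
\begin{equation}\label{eq:derived}
J_{j+1}^{Q_j}\leq[J_j,J_j].
\end{equation}
By (A3), $\Gamma_j$ contains $(\gamma_7\Gamma_{j+1})^{Q_j}$, and so $J_j$ contains
$(\gamma_{12}\Gamma_{j+1})^{Q_j}$. By (A1) and Lemma~\ref{lem:code}(i), the image of $J_j$ in
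$(\Gamma_{j+1}^{\mathrm{ab}})^{Q_j}$ contains $\cC\otimes\Gamma_{j+1}^{\mathrm{ab}}$. Hence $J_j$
projects onto each coordinate, and $[J_j,J_j]$ contains $(\gamma_{13}\Gamma_{j+1})^{Q_j}$. Now
Lemma~\ref{lem:code}(iii), with $E=\Gamma_{j+1}/\gamma_{13}\Gamma_{j+1}$, gives
\eqref{eq:derived}. In particular $\Gamma$ contains $J_i^{X_i}$ for every $i$.

The rest is the usual argument for branch groups \cite{Grigorchuk}. A nontrivial normal
subgroup contains an element $g$ that moves some vertex $x\in X_i$. If $u,v$ lie in the copy
of $J_i$ below $x$, then $[[g,u],v]=[u,v]$. So the normal subgroup contains
$[J_i,J_i]^{X_i}$, and hence $J_{i+1}^{X_{i+1}}$. By (A1), an element of $\sF_0$ that is trivial
in $G_i$ fixes $X_{i+1}$ and has all its sections there in $W_{i+1}$. Its image in $\Gamma$
therefore lies in $J_{i+1}^{X_{i+1}}$.
\end{proof}

To exclude Property~$(T)$ we use three known results.
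\begin{enumerate}[label=\textup{(\alph*)}]
\item (Ab\'ert \cite{Abert}.) Let a group of rooted tree automorphisms be transitive on each
level and contain a nontrivial element supported below each vertex. Then Haar almost every
finite tuple in its closure freely generates a free group.
\item (Dunwoody \cite{Dunwoody}.) If a finite solvable group $E$ is generated by fewer than
$k$ elements, then any two epimorphisms onto $E$ from the free group of rank $k$ differ by an
automorphism of the free group.
\item (Shalom \cite[Theorem~6.7]{Shalom}.) If a quotient $\sF/R$ of a finitely generated free
group has Property~$(T)$, then so does the quotient of $\sF$ by the normal closure of some
finite subset of $R$.
\end{enumerate}

\begin{proposition}\label{prop:notT}
For some admissible sequence, $\Gamma$ does not have Property~$(T)$.
\end{proposition}

\begin{proof}
Let $\mathcal R_j$ be the kernel of $\sF_0\to\sF_j\wr\Sym(X_j)$. These kernels increase with
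$j$. Both $\mathcal R_j$ and the action on $X_j$ depend only on
$\varphi_0,\ldots,\varphi_{j-1}$. We shall arrange that
\begin{equation}\label{eq:limit}
\ker(\sF_0\to\Gamma)=\bigcup_j\mathcal R_j.
\end{equation}

Start with any admissible sequence, and treat the elements $w\in\sF_0$ one at a time. Suppose
that $\varphi_0,\ldots,\varphi_{j-1}$ have been frozen. If $w\in\mathcal R_j$, or if $w$ moves a
vertex of $X_j$, there is nothing to do. Otherwise $w$ has a nontrivial section
$w'\in\sF_j$.

By \eqref{eq:derived}, result (a) applies to $\Gamma_j$, whose closure is the image of
$G^{(j)}$. Prescribing the root labels of a tuple in $G^{(j)}$ is a condition of positive
measure. So there is a homomorphism $\iota:\sF_j\to G^{(j)}$, with root labels given by
$\varepsilon_j$, such that $\iota(w')$ moves some vertex. Its image is dense, by
Lemma~\ref{lem:branch}.

Truncate $G^{(j)}$ at the level of that vertex. The result is a finite $p$-group generated by
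$\dim A_j-1$ elements. By (b), there is an automorphism $\alpha$ of $\sF_j$ such that, in this
truncation, $\iota$ is the given map $\sF_j\to G^{(j)}$ composed with $\alpha$. In particular
$\varepsilon_j\alpha=\varepsilon_j$, so $\varphi_j\alpha$ is admissible. Replace $\varphi_j$ by
$\varphi_j\alpha$. Then $w$ moves a vertex, and we freeze the sequence beyond the level of that
vertex. In the limit we obtain an admissible sequence satisfying \eqref{eq:limit}.

If $\Gamma$ had Property~$(T)$, then by (c) so would some $\sF_0/\mathcal R_j$. But by (A3), a
vertex stabilizer in this group, which has finite index, maps onto the free group $\sF_j$.
This is a contradiction.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:tower}]
Let $\Gamma$ be the group given by Proposition~\ref{prop:notT}. It is infinite, finitely
generated and residually $p$, and it does not have Property~$(T)$. By
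Proposition~\ref{prop:quotients}, each of its proper quotients is a quotient of some $G_i$,
and so is a finite $p$-group.

Let $E$ be a finite quotient of $\Gamma$ and let $T$ be any generating set of $E$. Fix an
epimorphism $G\to G_i\to E$. The preimage of $T\cup\{1\}$ generates $G$. It therefore contains
a set $S$ of $d$ elements that maps to a basis of the Frattini quotient, and $S$ generates $G$
topologically. Let $v$ be a unit vector in a representation $\pi$ of $E$ without nonzero
invariant vectors. By Proposition~\ref{prop:gap},
\[
d\,\max_{t\in T}\|\pi(t)v-v\|^2\geq\cE(v)\geq c.
\]
Thus $\kappa(E,T)\geq\sqrt{c/d}$ for all $E$ and $T$, and therefore
\[
\tu(\Gamma)\geq\sqrt{c/d}>0.
\]
The profinite completion of $\Gamma$ is the pro-$p$ group required in
Corollary~\ref{cor:tower}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abert}
M.~Ab\'ert,
\emph{Group laws and free subgroups in topological groups},
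Bull. London Math. Soc. \textbf{37} (2005), 525--534.

\bibitem{AB}
M.~Ab\'ert and L.~Babai,
\emph{Finite groups of uniform logarithmic diameter},
Israel J. Math. \textbf{158} (2007), 193--203.

\bibitem{BB}
O.~Becker and E.~Breuillard,
\emph{Uniform expansion in finite groups of Lie type},
preprint, 2026, arXiv:2608.00755.

\bibitem{BHV}
B.~Bekka, P.~de la Harpe, and A.~Valette,
\emph{Kazhdan's Property $(T)$},
Cambridge University Press, Cambridge, 2008.

\bibitem{BL}
Y.~Bilu and N.~Linial,
\emph{Lifts, discrepancy and nearly optimal spectral gap},
Combinatorica \textbf{26} (2006), 495--519.

\bibitem{BV}
A.~Bogdanov and E.~Viola,
\emph{Pseudorandom bits for polynomials},
SIAM J. Comput. \textbf{39} (2010), 2464--2486.

\bibitem{Bradford}
H.~Bradford,
\emph{New uniform diameter bounds in pro-$p$ groups},
arXiv:1410.3007.

\bibitem{BG}
E.~Breuillard and A.~Gamburd,
\emph{Strong uniform expansion in $\operatorname{SL}(2,p)$},
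Geom. Funct. Anal. \textbf{20} (2010), 1201--1209.

\bibitem{CMS}
I.~Chatterji, D.~Witte Morris, and R.~Shah,
\emph{Relative property $(T)$ for nilpotent subgroups},
Transform. Groups \textbf{23} (2018), 353--374.

\bibitem{CFKS}
H.~L. Cycon, R.~G. Froese, W.~Kirsch, and B.~Simon,
\emph{Schr\"odinger Operators},
Springer, Berlin, 1987.

\bibitem{Dunwoody}
M.~J. Dunwoody,
\emph{Nielsen transformations},
in \emph{Computational Problems in Abstract Algebra} (Oxford, 1967),
Pergamon, Oxford, 1970, 45--46.

\bibitem{GLY}
T.~Gelander, A.~Lubotzky, and J.~Yao,
\emph{Small Kazhdan constants for small generating sets of linear groups},
preprint, 2026, arXiv:2609.36098.

\bibitem{GZ}
T.~Gelander and A.~\.Zuk,
\emph{Dependence of Kazhdan constants on generating subsets},
Israel J. Math. \textbf{129} (2002), 93--98.

\bibitem{Grigorchuk}
R.~I. Grigorchuk,
\emph{Just infinite branch groups},
in \emph{New Horizons in pro-$p$ Groups},
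Progress in Mathematics, vol.~184, Birkh\"auser, Boston, 2000, 121--179.

\bibitem{LLPP}
C.~Lange, S.~Liu, N.~Peyerimhoff, and O.~Post,
\emph{Frustration index and Cheeger inequalities for discrete and continuous magnetic
Laplacians},
Calc. Var. Partial Differential Equations \textbf{54} (2015), 4165--4196.

\bibitem{LN}
R.~Lidl and H.~Niederreiter,
\emph{Finite Fields},
2nd ed., Cambridge University Press, Cambridge, 1997.

\bibitem{LW}
A.~Lubotzky and B.~Weiss,
\emph{Groups and expanders},
in \emph{Expanding Graphs} (Princeton, NJ, 1992),
Amer. Math. Soc., Providence, RI, 1993, 95--109.

\bibitem{LY}
A.~Lubotzky and J.~Yao,
\emph{Non uniform Kazhdan constant for linear groups},
preprint, 2026, arXiv:2608.03561.

\bibitem{NN}
B.~H. Neumann and H.~Neumann,
\emph{Embedding theorems for groups},
J. London Math. Soc. \textbf{34} (1959), 465--479.

\bibitem{Osin}
D.~V. Osin,
\emph{Kazhdan constants of hyperbolic groups},
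Funct. Anal. Appl. \textbf{36} (2002), 290--297.

\bibitem{OS}
D.~Osin and D.~Sonkin,
\emph{Uniform Kazhdan groups},
preprint, 2006, arXiv:math/0606012.

\bibitem{Shalom}
Y.~Shalom,
\emph{Rigidity of commensurators and irreducible lattices},
Invent. Math. \textbf{141} (2000), 1--54.

\bibitem{Yao}
J.~Yao,
\emph{Kazhdan constants for two-element generating sets of
$\operatorname{SL}_n(\mathbb Z)$},
preprint, 2026, arXiv:2609.16631.

\end{thebibliography}
\end{document}
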